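\documentclass{article}

\usepackage[utf8]{inputenc}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\ad}{ad}
\newcommand{\G}{\mathcal{G}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\pf}{\noindent \textbf{Proof:} }
\newcommand{\step}[1]{\medskip \noindent \textbf{#1}}

\begin{document}

\title{Effective Superrigidity and the Smallest Embeddings of $\Out(F_n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that for all large $n$ the smallest $m>n$ for which $\Out(F_n)$ embeds in $\Out(F_m)$ is $p^n(n-1)+1$, where $p$ is the smallest prime not dividing $n-1$. This answers a question of Bridson and Vogtmann. More generally we find all $m \le (\log n)^{3n/2}$ for which there is such an embedding.
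\end{abstract}

\section{Introduction}

An embedding of $\Out(F_n)$ in $\Out(F_m)$ with $m>n$ is hard to write down, because enlarging a basis does not respect inner automorphisms. The standard source of examples is a finite cover of graphs. Concretely, if $K \le F_n$ is characteristic of finite index and the sequence
\begin{equation}\label{seq}
1 \to F_n/K \to \Aut(F_n)/K \to \Out(F_n) \to 1
\end{equation}
splits, then restricting automorphisms to $K$ embeds $\Out(F_n)$ in $\Out(K)$. Bogopolski and Puga \cite{BP} found splittings for $K=[F_n,F_n]F_n^\ell$ with $\ell$ odd and coprime to $n-1$. Bridson and Vogtmann \cite{BV2} showed that for these $K$ there is a splitting exactly when $\ell$ is coprime to $n-1$.

In their problem list (\cite{BV1} Question 20) Bridson and Vogtmann ask which $m$ admit an embedding, which is the smallest, and whether all large $m$ do. The closest earlier results we know of are these:

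\begin{enumerate}

\item The construction above gives $m=p^n(n-1)+1$, with $p$ the smallest prime not dividing $n-1$. Nonabelian covers can also be used, following Aramayona, Leininger, and Souto \cite{ALS}, but their method gives doubly exponential $m$.

\item Khramtsov \cite{Kh} excluded $m=n+1$, Bridson and Vogtmann \cite{BV2} excluded $m$ up to about $2n$, and Kielak \cite{Ki} excluded $n<m<\binom n2$ for $n \ge 6$. The last two results rest on an analysis of finite subgroups.

\item For $m=n$ there are rigidity theorems even for finite index subgroups, see \cite{FH} and \cite{HW}. For arbitrary $m$, Hanany \cite{Han} recently proved that homomorphisms $\Aut(F_n) \to \Out(F_m)$ send inner automorphisms to polynomially growing elements.

\end{enumerate}

Our approach is modeled on Harman's effective form of superrigidity for $SL_n(\mathbb{Z})$ \cite{Har}. Superrigidity determines a representation of $SL_n(\mathbb{Z})$ up to a finite piece of data, whose size he calls the depth. He reads the depth off from elementary matrices, bounds it using the dimension, and propagates it from a few adjacent ranks to all ranks. We carry out the same three steps with elementary automorphisms of $F_n$. The outcome is that the upper bound above is exact.

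\medskip

\noindent \textbf{Theorem \ref{main}} \emph{Let $p$ be the smallest prime not dividing $n-1$.}
\begin{enumerate}
\item \emph{If $n$ is sufficiently large, or if $n \ge 72$ is even, the smallest $m>n$ such that $\Out(F_n)$ embeds in $\Out(F_m)$ is $p^n(n-1)+1$.}
\item \emph{If $n$ is sufficiently large and $n<m\le (\log n)^{3n/2}$, there is an embedding if and only if $m=\ell^n(n-1)+1$ with $\ell>1$ coprime to $n-1$. Every such embedding comes from a splitting of (\ref{seq}) with $K=[F_n,F_n]F_n^\ell$.}
\end{enumerate}

\noindent \textbf{Remark:} The threshold for ``sufficiently large'' is effective but enormous. We do not determine the set of $m$ beyond the stated range, although we do show that it omits arbitrarily large $m$ (Corollary \ref{cong}).

\medskip

Several other ideas are borrowed. Conjugating a diagonal subgroup onto a factor is the trick of Formanek and Procesi \cite{FP}. The use of centralizers of Nielsen automorphisms follows Bridson \cite{Br}. The canonical system of free factors in Proposition \ref{criterion} is adapted from Guirardel and Horbez \cite{GH}. Lemma \ref{noZ} is a cohomological relative of a theorem of Farb and Hensel \cite{FHe}. Redundant generating sets are a standard tool in the study of product replacement, see \cite{Lub}.

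\medskip

\noindent Here is the layout of the paper:

\begin{itemize}

\item Section \ref{depth} defines the depth of a homomorphism coming from a finite cover, and shows that all covers of small depth are abelian.

\item Section \ref{embed} shows that embeddings come from finite covers, and deduces the main theorem.

\item Section \ref{apps} gives two further consequences.

\item Section \ref{future} lists some questions left open.

\end{itemize}

\section{Finite covers and depth for $\Out(F_n)$}\label{depth}

We fix a basis $x_1,\dots,x_n$ of $F_n$, write $\ad(b)$ for conjugation by $b$, and identify $F_n$ with the group of inner automorphisms. Representations are complex, and a \emph{constituent} is an irreducible subrepresentation.

\subsection{Covering homomorphisms}

Suppose $\Aut(F_n)$ acts on a finite set $\Omega$, with $F_n$ acting transitively. Let $E$ be the stabilizer of a point and put $K=E\cap F_n$. Then $E/K=\Out(F_n)$, so the action of $E$ on $K$ gives a homomorphism
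$$\Out(F_n) \to \Out(K), \qquad \text{rank}(K)=|\Omega|(n-1)+1.$$
We call this a \emph{covering homomorphism} of \emph{depth} $|\Omega|$. We do not assume that $K$ is normal in $F_n$. If it is, then it is the kernel of the action of $F_n$, hence characteristic, and $E/K$ splits (\ref{seq}). The abelian case is completely understood.

\begin{theorem}\label{BV} \textbf{(\cite{BV2} Theorem A and Corollary A)} Let $K \le F_n$ be characteristic with $F_n/K$ finite abelian. Then (\ref{seq}) splits if and only if $K=[F_n,F_n]F_n^\ell$ with $\ell$ coprime to $n-1$. In that case $\Out(F_n)$ embeds in $\Out(F_m)$ for $m=\ell^n(n-1)+1$.
\end{theorem}

\subsection{Elementary automorphisms}

For $I \subseteq \{1,\dots,n\}$ let $B_I=\langle x_i : i\in I\rangle$ and $Y_I=\{x_i^{\pm1} : i \notin I\}$. We view $\Aut(B_I)$ as a subgroup of $\Aut(F_n)$ fixing $Y_I$. For $y\in Y_I$ and $u \in B_I$ let $\tau_y(u)$ be the automorphism
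$$y \mapsto u^{-1}y$$
which fixes the basis elements other than $y^{\pm1}$. The maps $\tau_y : B_I \to \Aut(F_n)$ are homomorphisms with commuting images, and $\gamma\tau_y(u)\gamma^{-1}=\tau_y(\gamma u)$ for $\gamma \in \Aut(B_I)$. For $Y\subseteq Y_I$ put $\tau_Y(u)=\prod_{y\in Y}\tau_y(u)$.

\begin{lemma}\label{elem} Let $y,y' \in Y_I$ with $y'\ne y^{\pm1}$, and let $u\in B_I$.
\begin{enumerate}
\item The automorphism $y'\mapsto y^{-1}y'$ conjugates $\tau_y(u)$ to $\tau_y(u)\tau_{y'}(u)$. Consequently, if $y_1,\dots,y_j \in Y_I$ are distinct basis elements, the conjugacy class of $\tau_{y_1}(u_1)\cdots\tau_{y_j}(u_j)$ depends only on the set $\{u_1,\dots,u_j\}\setminus\{1\}$.
\item $\tau_y(B_I)$ commutes with $\ad(B_I)$, and $\ad(y)\tau_y(u)\ad(y)^{-1}=\ad(u)\tau_y(u)$.
\item In $\Out(F_n)$, the element $\tau_{Y_I}(u)$ equals conjugation by $u$ viewed in $\Aut(B_I)$.
\item If $|I|\le n-3$ then $\tau_y(u)$ lies in the commutator subgroup of its centralizer.
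\end{enumerate}
\end{lemma}

\pf Parts 1--3 are direct calculations. For part 4 take three basis elements $y_1,y_2,y_3\in Y_I$ and write $\tau_i=\tau_{y_i}(u)$. By part 1 we may replace $\tau_y(u)$ by $\alpha=\tau_1\tau_2\tau_3$. The centralizer of $\alpha$ contains the $\tau_i$, the permutations of the $y_i$, and
$$(y_1,y_2,y_3)\mapsto(y_2,\ y_3,\ y_3y_2^{-1}y_1).$$
The last automorphism conjugates $\tau_1$ to $\tau_1\tau_2$. So all the $\tau_i$ die in the abelianization of the centralizer. $\square$

\subsection{Bounding constituents in terms of dimension}

A small representation of a free group of large rank is moved around a great deal by automorphisms.

\begin{lemma}\label{orbit} Let $U$ be an irreducible representation of dimension $d$, with finite image, of a free group $B$ of rank $r$.
\begin{enumerate}
\item Suppose $s$ basis elements generate a subgroup $B'$ which acts irreducibly, with image of order $g$. Then the $\Aut(B)$-orbit of the isomorphism class of $U$ has at least $g^{r-s}$ elements.
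\item There is such a $B'$ with $s \le d^2$. Hence the orbit has at least $d^{2(r-d^2)}$ elements.
\end{enumerate}
\end{lemma}

\pf Multiplying the other basis elements by elements of $B'$ turns $U$ into $g^{r-s}$ different representations which agree on $B'$. By Schur's lemma an isomorphism between two of them is a scalar, so they are pairwise nonisomorphic. For part 2, choose basis elements one at a time so that each enlarges the subalgebra of $\text{End}(U)$ generated so far. At the end the image of $B'$ spans $\text{End}(U)$, so $g\ge d^2$. $\square$

\medskip

We can now give the key estimate.

\begin{proposition}\label{small} Let $V$ be a representation of $\Aut(F_n)$ with finite image and $\dim V\le N$. Suppose $r,j_0,D$ are positive integers such that
\begin{enumerate}[(i)]
\item $r\ge 2D^2$ and $r+j_0+2\cdot(2D)!-1\le n$,
\item $d^{2(r-d^2)}>N$ for every integer $d$ with $D<d\le N^{1/j_0}$.
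\end{enumerate}
Then every constituent of $V$ as a representation of $F_n$ has dimension at most $D^2$.
\end{proposition}

\pf Put $B=\langle x_1,\dots,x_r\rangle$, $k=n-r$, and $\tau_i=\tau_{x_{r+i}}$ for $i \le k$. There are four steps.

\step{Step 1: Some factor is small.} Let $j_0\le j\le k$. A constituent of $V$ under $\tau_1(B)\times\dots\times\tau_j(B)$ has the form $U_1\boxtimes\dots\boxtimes U_j$, and some $U_i$ has dimension $d\le N^{1/j_0}$. The group $\Aut(B)$ permutes the at most $N$ isomorphism classes of constituents of $\tau_i(B)$. So $d^{2(r-d^2)}\le N$ by Lemma \ref{orbit}, and $d\le D$ by (ii).

\step{Step 2: Every factor is small.} Put $\Lambda=(2D)!$. By the Amitsur--Levitzki theorem \cite{AL}, the algebra of $d\times d$ matrices satisfies the standard identity
$$s_{2D}(z_1,\dots,z_{2D})=\sum_{\pi}\text{sgn}(\pi)z_{\pi(1)}\cdots z_{\pi(2D)}=0$$
if and only if $d\le D$. Given $b,b_1,\dots,b_{2D}\in B$, write
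$$a=s_{2D}(b_1,\dots,b_{2D})\,b=\sum_{u\in A}c_uu \in \mathbb{Z}[B],$$
where $A$ is the support of $a$. Note that $\sum|c_u|\le\Lambda$. Let $t_j$ be the trace of $\tau_1(a)\cdots\tau_j(a)$ on $V$. By Step 1, $t_j=0$ for $j_0\le j\le k$.

By Lemma \ref{elem}, the trace of $\tau_1(u_1)\cdots\tau_j(u_j)$ is a function $f(A')$ of the set $A'=\{u_1,\dots,u_j\}$ alone. M\"obius inversion gives numbers $h(A'')$ with $f(A')=\sum_{A'\subseteq A''\subseteq A}h(A'')$. Expanding the product, we get
$$t_j=\sum_{A''\subseteq A}h(A'')\Big(\sum_{u\in A''}c_u\Big)^j \qquad (1\le j\le k).$$
So $t_j$ is a fixed linear combination of the powers $c^j$, where $c$ runs over the $2\Lambda$ nonzero integers with $|c|\le\Lambda$. By (i) it vanishes for $2\Lambda$ consecutive values of $j$. By the Vandermonde determinant all its coefficients vanish, and so $t_1=0$.

This holds for every $b$, and the trace form is nondegenerate on the semisimple algebra spanned by the image of $\tau_1(B)$. Hence $s_{2D}(b_1,\dots,b_{2D})$ acts as zero through $\tau_1$. By multilinearity that algebra satisfies $s_{2D}$. So all constituents of $\tau_1(B)$ have dimension at most $D$.

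\step{Step 3: Pass to inner automorphisms.} A constituent $U_0$ of $\ad(B)$ occurs in a constituent $U_0\boxtimes U_1$ of $\ad(B)\times\tau_1(B)$. By Lemma \ref{elem} the diagonal copy of $B$ in this product is conjugate to $\tau_1(B)$. So the $B$-representation $U_0\otimes U_1$ has a constituent $U_2$ of dimension at most $D$. Then $U_0$ embeds in $U_2\otimes U_1^*$, and $\dim U_0\le D^2$.

\step{Step 4: Propagate to $F_n$.} Let $V'$ be the sum of the $F_n$-constituents of dimension greater than $D^2$, and suppose $V'\ne0$. It is invariant under $\Aut(F_n)$. Therefore the largest dimension $d(s)$ of a constituent of $V'$ under $B_I \le F_n$ depends only on $s=|I|$. By Step 3,
$$1=d(0)\le d(2)\le\dots\le d(2D^2)\le D^2,$$
so $d(s)=d(s+2)=d \le D^2$ for some $s$.

Fix $I$ of size $s$ and a $B_I$-constituent $U$ of $V'$ of dimension $d$. Let $W=U\otimes W'$ be its isotypic component. Take $i,i'\notin I$ and decompose $V'$ into irreducibles for $B^+=B_{I\cup\{i,i'\}}$. A summand containing a copy of $U$ has dimension at most $d$, so it restricts to $U$. Hence $W$ is a sum of such summands, and the image of $\mathbb{C}[B^+]$ in $\text{End}(W)$ is a product of copies of $\text{End}(U)$ in which $\mathbb{C}[B_I]$ maps onto the diagonal. In other words the image is $\text{End}(U)\otimes Z$ with $Z\subseteq\text{End}(W')$ commutative.

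Thus every $x_i$ preserves $W$ and acts as a $d\times d$ matrix with entries in $\text{End}(W')$. Since $i,i'$ were arbitrary, all these entries commute with each other. If $w'$ is a common eigenvector, then $U\otimes w'\subseteq V'$ is $F_n$-invariant of dimension $d\le D^2$. This is a contradiction. $\square$

\subsection{Covers of small depth}

\begin{theorem}\label{abelian} Suppose $\Aut(F_n)$ acts on a finite set $\Omega$ with $F_n$ transitive. Assume either that $n$ is sufficiently large and $|\Omega|\le(\log n)^{3n/2}$, or that $n\ge72$ is even and $|\Omega|\le2^n$. Then the stabilizer of a point in $F_n$ is $K=[F_n,F_n]F_n^\ell$ for some $\ell$ coprime to $n-1$.
\end{theorem}

\pf By Theorem \ref{BV} it is enough to show that $F_n$ acts through an abelian group. Equivalently, all $F_n$-constituents of $V=\mathbb{C}[\Omega]$ should be one dimensional.

In the second case apply Proposition \ref{small} with $N=2^n$, $D=1$, $r=n/2+5$, and $j_0=n/2-8$. For $n\ge72$ we have $N^{1/j_0}<6$, and (ii) holds for $d=2,3,4,5$. This finishes that case.

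In the first case take
$$N=(\log n)^{3n/2},\quad r=\lfloor 4n/5\rfloor,\quad j_0=\lfloor n/10\rfloor,\quad D=\lfloor(\log n)^{19/20}\rfloor.$$
Then $(2D)!=n^{o(1)}$, which gives (i). If $D<d\le N^{1/j_0}$ then $d\le(\log n)^{16}$, so
$$d^{2(r-d^2)}\ge(\log n)^{1.52n-o(n)}>N,$$
which gives (ii). Hence a constituent $U$ of largest dimension has dimension $d\le(\log n)^2$.

The constituents of $V$ are exactly the irreducible representations of $F_n$ with a nonzero $K$-fixed vector. There are at most $N$ of them, and $\Aut(F_n)$ permutes them.

We claim that the image $Q$ of $F_n$ in $GL(U)$ is generated by at most $n/2$ basis elements. Start with at most $d^2$ of them acting irreducibly, and keep adding one which enlarges the image. Each addition at least doubles its order. If we reached $\lfloor n/2\rfloor$ elements, Lemma \ref{orbit} would give an orbit of size at least $2^{(\lfloor n/2\rfloor-d^2)n/2}>N$. This proves the claim.

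After precomposing $U$ with a permutation of the basis and with elementary automorphisms, we may therefore assume that $x_i$ acts trivially for $i>\lfloor n/2\rfloor$. Permuting the basis again gives a constituent $U'$, with the same image, on which $x_i$ acts trivially for $i\le\lfloor n/2\rfloor$. Now $F_n$ acts on $U\otimes U'$ through all of $Q\times Q$, hence irreducibly. Moreover $U\otimes U'$ has a nonzero $K$-fixed vector, since both factors do. So it is a constituent of $V$. Thus $d^2\le d$, and $d=1$. $\square$

\section{Embeddings of $\Out(F_n)$}\label{embed}

To use Theorem \ref{abelian} we have to extract a finite set $\Omega$ from an abstract embedding. We will read it off from the images of the elementary automorphisms. Throughout, $F$ is a finitely generated nonabelian free group.

\subsection{Germs and twistings}

Let $H$ be a finitely generated group. A \emph{germ} of a map from $H$ is a map defined on a finite index subgroup, where two maps are identified if they agree on a finite index subgroup. Statements about germs are meant to hold on some finite index subgroup. Roots in $F$ are unique, so two homomorphisms to $F$ with the same germ agree wherever both are defined.

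Let $\G=\G(H)$ be the set of germs of homomorphisms $H\to F$ with nonabelian image. The group $F$ acts freely on $\G$ by conjugation, and we write this action as $\theta\mapsto g\theta$.

We will use \emph{Baumslag's lemma} \cite{Ba}: if $a_1,\dots,a_k\in F$ are nontrivial and no two consecutive ones commute, then $a_1^t\cdots a_k^t\ne1$ for all large $t$.

\begin{lemma}\label{free} Under pointwise multiplication of germs of maps $H\to F$, the set $\G$ is a basis of a free group.
\end{lemma}

\pf Let $\theta_1,\dots,\theta_k\in\G$ with $\theta_i\ne\theta_{i+1}$, and let $e_i\ne0$ be integers. Embed $F$ in $PSL_2(\mathbb{C})$. Let $H'$ be any finite index subgroup small enough that the Zariski closure $Z$ of $(\theta_1,\dots,\theta_k)(H')$ is connected.

Nonabelian subgroups of $F$ are Zariski dense. So the projection of $Z$ to two consecutive factors is either everything or the graph of a nontrivial inner automorphism. In neither case do the two coordinates commute identically. As $Z$ is irreducible, there is $u\in H'$ such that the $\theta_i(u)$ are nontrivial and no two consecutive ones commute. Then $\prod_i\theta_i(u^t)^{e_i}\ne1$ for large $t$. $\square$

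\subsubsection*{The forest of lifts}

Fix a germ of a homomorphism $\psi:H\to\Out(F)$. A \emph{lift} is a germ of a homomorphism $\sigma:H\to\Aut(F)$ inducing $\psi$. The group $F$ acts on lifts by conjugation. The stabilizer of $\sigma$ is the subgroup $\Fix(\sigma)$ of elements fixed by the germ $\sigma$.

Draw an arrow $\sigma\to\sigma'$ labeled $\theta\in\G$ whenever $\sigma'(u)=\ad(\theta(u))\sigma(u)$. By Lemma \ref{free} the resulting graph is a forest, and $F$ acts on it with trivial edge stabilizers. Since $\sigma$, $\sigma'$, and $\theta$ are all homomorphisms, $\sigma$ fixes the image of $\theta$ pointwise. At most one lift does this, so an arrow is determined by its label. The construction is natural under automorphisms of $H$ and $F$.

A \emph{free splitting} is a minimal simplicial $F$-tree with trivial edge stabilizers, and a point counts as the trivial one. Call it \emph{invariant} if the germ $\psi$ preserves it. Then every lift acts on it, and for each edge $e$ a unique lift $\sigma_e$ fixes $e$.

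We say $\psi$ is a \emph{twisting} along an invariant free splitting $S$ if one can choose lifts $\sigma_v$ for the vertices, equivariantly under $F$, such that:
\begin{enumerate}
\item $\sigma_v$ fixes $v$ and acts trivially on the stabilizer of $v$.
\item For each edge $e$ at $v$ we have $\sigma_e=\ad(\theta_{v,e})\sigma_v$, where $\theta_{v,e}$ is trivial or lies in $\G$.
\end{enumerate}
Note that $\theta_{v,e}$ takes values in the stabilizer of $v$.

\begin{lemma}\label{tree} Let $\psi$ be a twisting along $S$. One component of the forest contains all the $\sigma_v$, all the $\sigma_e$, and all lifts with nonabelian fixed subgroup. Its minimal $F$-invariant subtree $T(\psi)$ does not depend on $S$, and the labels on $T(\psi)$ form the set
$$\J(\psi)=\{\theta_{v,e}\}\setminus\{1\}.$$
This set is a finite union of $F$-orbits, and it is empty only if the germ $\psi$ is trivial.
\end{lemma}

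\pf The lifts $\sigma_v,\sigma_e$ map the barycentric subdivision of $S$ equivariantly into one component. Each half-edge goes to a point or to the arrow $\theta_{v,e}$.

Suppose a lift $\sigma$ fixes a finitely generated nonabelian subgroup $L$. Then $\sigma$ commutes with $L$ on $S$. If $L$ fixes a vertex $v$ then so does $\sigma$, and $\sigma=\sigma_v$ because both fix $L$. Otherwise $\sigma$ fixes the minimal subtree of $L$ pointwise, so $\sigma=\sigma_e$ for some $e$.

If every $\theta_{v,e}$ is trivial, the image of $S$ is a single lift with fixed subgroup $F$, and $\psi$ is trivial. Otherwise some $\sigma_v$ has nonabelian fixed subgroup. Either way the component is independent of $S$.

The image of $S$ contains $T(\psi)$. Conversely suppose $\theta_{v,e}\ne1$. Choose a translate $v'$ of $v$ on the far side of $e$. Only half-edges at $v$ can map to the arrow $\theta_{v,e}$, so the image of the path from $v$ to $v'$ crosses this arrow exactly once. Its endpoints have nontrivial stabilizers, and so they lie in $T(\psi)$. Hence the arrow does too. $\square$

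\medskip

Let $\sigma$ be a lift with nonabelian fixed subgroup, so that $\sigma\in T(\psi)$, and let $g\in F$. The lift $g\sigma$ is $u \mapsto \ad(g\cdot\sigma(u)(g)^{-1})\sigma(u)$. Therefore
\begin{equation}\label{word}
g\cdot\sigma(u)(g)^{-1}=\theta_k(u)^{\varepsilon_k}\cdots\theta_1(u)^{\varepsilon_1},
\end{equation}
where $\theta_1,\dots,\theta_k\in\J(\psi)$ are the labels along the geodesic from $\sigma$ to $g\sigma$, and the signs $\varepsilon_i$ record the directions of the arrows. By Lemma \ref{free} this is the only reduced word representing the left hand side.

\subsection{A criterion for being a twisting}

We need two standard results.

\begin{itemize}

\item The Kolchin theorem of Bestvina, Feighn, and Handel \cite{BFH2}: a finitely generated subgroup of $\Out(F)$ consisting of polynomially growing elements virtually preserves a nontrivial free splitting.

\item An edge of a free splitting partitions $\partial F$ into two clopen sets, and two edges \emph{cross} if all four intersections are nonempty. An edge crosses only finitely many edges of a given free splitting. Two free splittings without crossing edges have a unique least common refinement. A family of distinct one-edge free splittings without crossing edges has at most $3\,\text{rank}(F)-3$ members. See \cite{SS} and \cite{Hat}.

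\end{itemize}

\begin{proposition}\label{criterion} Let $H$ be a finitely generated normal subgroup of a group $\Gamma$. Let $\psi:\Gamma\to\Out(F)$ be a homomorphism such that $\psi(H)$ consists of polynomially growing elements. Assume that:
\begin{enumerate}[(a)]
\item Whenever a finite index subgroup of $\Gamma$ acts on a tree, a finite index subgroup of $H$ fixes a point.
\item A germ of a homomorphism $H\to\mathbb{Z}$ with finite $\Gamma$-orbit is trivial.
\end{enumerate}
Then $\psi|_H$ is a twisting.
\end{proposition}

\pf The hypotheses pass to finite index subgroups of $\Gamma$. We induct on the rank of $F$. Lifts and invariance refer to $\psi|_H$. Let $\tilde\Gamma$ be the extension of $\Gamma$ by $F$ defined by $\psi$; it acts on the set of lifts.

\step{Step 1: Lifts fixing an edge.} Call a lift \emph{cutting} if it equals $\sigma_e$ for an edge $e$ of some invariant free splitting. Let $S'$ be another invariant free splitting. If $e$ crosses some edges of $S'$, then $\sigma_e$ permutes this finite set, and so $\sigma_e=\sigma_{e'}$ for each such edge $e'$. If it crosses none, then $\sigma_e$ fixes $e$ in the least common refinement of $S'$ and the one-edge splitting given by $e$.

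In both cases $\sigma_e$ fixes a point of $S'$. We also see that cutting lifts in different $F$-orbits give one-edge splittings which do not cross. So there are only finitely many $F$-orbits of cutting lifts.

\step{Step 2: A maximal splitting.} Choose an invariant free splitting $S$ with as many distinct one-edge collapses as possible. It is nontrivial by the Kolchin theorem. Let $v$ be a vertex with stabilizer $A$. Maximality implies the following.

\begin{itemize}
\item[$(*)$] There is no nontrivial free splitting $T$ of $A$ on which the lifts fixing $v$ act compatibly, in such a way that $\sigma_e$ fixes a point of $T$ for each edge $e$ at $v$.
\end{itemize}

Indeed, we could otherwise replace $v$ by $T$ and reattach each $e$ at a fixed point of $\sigma_e$, equivariantly. This would be an invariant refinement in which $A$ fixes no point.

By Step 1 and $(*)$, the group $A$ fixes a point in every invariant free splitting $S'$, since otherwise its minimal subtree in $S'$ could serve as $T$. So the set $\mathcal{A}$ of nontrivial vertex stabilizers is the same for all maximal $S$. Hence it is invariant under $\tilde\Gamma$.

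Let $\mathcal{P}$ be the set of pairs $(\sigma,A)$ where $\sigma$ is cutting and normalizes $A\in\mathcal{A}$. It is $\tilde\Gamma$-invariant. In such a pair $\sigma$ fixes the vertex $v$ of $A$. Either $\sigma=\sigma_e$ for an edge $e$ at $v$, or $v$ is the only vertex $\sigma$ fixes. So $\mathcal{P}$ is a finite union of $F$-orbits.

\step{Step 3: The action on vertex groups is trivial.} Let $A\in\mathcal{A}$ be nonabelian, with vertex $v$. It is a proper free factor. A finite index subgroup of $\Gamma$ preserves its conjugacy class, which gives a homomorphism $\psi_A$ to $\Out(A)$. By induction $\psi_A$ is a twisting on $H$. Suppose its germ on $H$ is nontrivial. Then $T=T(\psi_A|_H)$ is a nontrivial free splitting of $A$, and by naturality the normalizer $\tilde\Gamma_A$ of $A$ in $\tilde\Gamma$ acts on it.

Let $e$ be an edge at $v$ and put $\rho=\sigma_e|_A$. As $\mathcal{P}/F$ is finite, the stabilizer $\Gamma_\rho$ of $\rho$ in $\tilde\Gamma_A$ maps onto a finite index subgroup of $\Gamma$. The kernel is $\Fix(\rho)\le A$, and $\Gamma_\rho$ contains the copy of a finite index subgroup of $H$ given by $\sigma_e$. We check that $\rho$ fixes a point of $T$.

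\begin{itemize}
\item If $\Fix(\rho)$ is trivial, this is (a).
\item If $\Fix(\rho)$ is nonabelian, then $\rho$ is itself a vertex of $T$.
\item If $\Fix(\rho)$ is infinite cyclic, then it has a unique fixed vertex or an axis, which $\Gamma_\rho$ preserves. In the case of an axis, the translation homomorphism of $\rho$ is $\Gamma_\rho$-invariant up to sign. So it is trivial by (b).
\end{itemize}

This contradicts $(*)$. Hence there is a lift $\sigma_v$ acting trivially on $A$, and it is unique.

\step{Step 4: There is no abelian twisting.} With $A$ nonabelian and $(\sigma,A)\in\mathcal{P}$, write $\sigma=\ad(\theta)\sigma_v$. Then $\theta$ is a homomorphism to $A$, since $\sigma_v$ fixes $A$. The germs $\theta$ arising in this way form a $\tilde\Gamma$-invariant finite union of $F$-orbits. By (b), none of them has nontrivial cyclic image.

If $A$ is infinite cyclic, it fixes each of the finitely many $\sigma$ with $(\sigma,A)\in\mathcal{P}$. Any two of these differ by a homomorphism to $A$, which is trivial by (b) for the same reason. So all edges $e$ at $v$ have the same $\sigma_e$. This is also true when the stabilizer of $v$ is trivial. In these two cases we take $\sigma_v=\sigma_e$. $\square$

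\subsection{Images of elementary automorphisms}

From now on $n\ge13$ and $\phi:\Out(F_n)\to\Out(F)$ is a homomorphism. Let $\mathcal{E}$ be the group of pairs $(\alpha,\Phi)\in\Aut(F_n)\times\Aut(F)$ with $\phi([\alpha])=[\Phi]$. It acts on germs by $\theta\mapsto\Phi\theta\alpha^{-1}$.

For $r\ge5$ the group $\Aut(F_r)$ has property (T), by \cite{KNO} and \cite{KKN}. So its finite index subgroups have finite abelianization, and they fix a point whenever they act on a tree.

\begin{lemma}\label{noZ} If $B$ is free of finite rank at least $5$, a germ of a homomorphism $B\to\mathbb{Z}$ with finite $\Aut(B)$-orbit is trivial.
\end{lemma}

\pf Suppose not. Define all members of the orbit on one characteristic finite index subgroup $K$, and let $R$ be the intersection of their kernels. Then $Q=B/R$ is an infinite characteristic quotient, with the abelian normal subgroup $L=K/R$ of finite index.

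A finite index subgroup of $\Aut(B)$ acts trivially on both $L$ and $Q/L$, and hence acts on $Q$ through an abelian group. So $\Aut(B)$ acts on $Q$ through a finite group. In particular the center of $Q$ has finite index, so $H_1(Q;\mathbb{Q})\ne0$. This is a nonzero quotient of $H_1(B;\mathbb{Q})$ on which $\Aut(B)$ acts with finite image, which is impossible. $\square$

\medskip

Call $I$ \emph{admissible} if $5\le|I|\le n-3$. For such $I$ the group $P_I=\prod_{y\in Y_I}\tau_y(B_I)$ is a direct product of copies of $B_I$, and it injects into $\Out(F_n)$.

\begin{lemma}\label{twist} If $I$ is admissible then $\phi|_{P_I}$ is a twisting.
\end{lemma}

\pf We apply Proposition \ref{criterion} with $H=P_I$ and $\Gamma=P_I\Aut(B_I)\le\Out(F_n)$. Condition (b) is Lemma \ref{noZ} applied to each factor.

Next we check growth. By \cite{BFH1}, an element of $\Out(F)$ has finitely many attracting laminations, and it has none exactly when it grows polynomially. The stabilizer of each lamination has an expansion factor homomorphism to $\mathbb{R}$, which is nonzero on a power of the element. Suppose $\phi(\tau_y(u))$ had an attracting lamination. Then a finite index subgroup of the centralizer of $\tau_y(u)$ would have a homomorphism to $\mathbb{R}$ nonzero on a power of $\tau_y(u)$. That power is central, so the transfer to the whole centralizer is also nonzero on it. This contradicts part 4 of Lemma \ref{elem}. Products of commuting polynomially growing elements grow polynomially, so all elements of $\phi(P_I)$ do.

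For (a), let $\Gamma'\le\Gamma$ have finite index and act on a tree. Choose a characteristic finite index subgroup $K\le B_I$ with $\tau_y(K)\le\Gamma'$ for all $y$. Suppose some $\tau_y(u)$ with $u\in K$ is hyperbolic.

If all hyperbolic elements of $\tau_y(K)$ share an axis, then $\Gamma'\cap\Aut(B_I)$ preserves it. Translation along this axis contradicts Lemma \ref{noZ}. Otherwise there are two different axes, and so each other factor $\tau_{y'}(K)$ fixes the axis of $\tau_y(u)$ pointwise. Then $\tau_{Y_I}(u)$ is hyperbolic. But it lies in $\Gamma'\cap\Aut(B_I)$ by Lemma \ref{elem}, and that group fixes a point.

So each $\tau_y(K)$ consists of elliptic elements. Being finitely generated, it fixes a point. These groups commute, so they have a common fixed point. $\square$

\medskip

Commuting subgroups of $F$ generate a nonabelian group only if one of them is trivial. So each member of $\J(\phi|_{P_I})$ factors through a single factor $\tau_y(B_I)$. Restricting the twisting, we see that each $\phi\tau_Y:B_I\to\Out(F)$ is a twisting along the same splitting. Lemma \ref{tree} then gives
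\begin{equation}\label{union}
\J(\phi\tau_Y)=\bigcup_{y\in Y}\J(\phi\tau_y)\subseteq\G(B_I).
\end{equation}

\begin{lemma}\label{JI} Let $I$ be admissible.
\begin{enumerate}
\item The set $\J_I=\J(\phi\tau_y)\subseteq\G(B_I)$ does not depend on $y\in Y_I$.
\item If $(\alpha,\Phi)\in\mathcal{E}$ and $\alpha\in\Aut(B_I)$, then $(\alpha,\Phi)$ preserves $\J_I$. If instead $\alpha$ permutes the basis, it carries $\J_I$ to $\J_{\alpha(I)}$.
\item $\J_I$ is preserved by $\theta\mapsto\theta\circ\ad(b)$ for $b\in B_I$.
\item If $I\subseteq I'$ are admissible, each member of $\J_{I'}$ restricts to a trivial or nonabelian germ on $B_I$. The nontrivial restrictions form $\J_I$.
\end{enumerate}
\end{lemma}

\pf Suppose $y'\ne y^{\pm1}$. By Lemma \ref{elem} the homomorphisms $\tau_y$, $\tau_{y'}$, and $\tau_{\{y,y'\}}$ are conjugate. So their sets $\J$ contain the same finite number of $F$-orbits, and (\ref{union}) forces the three sets to be equal. We compare $y$ with $y^{-1}$ through a third element. This proves part 1, and part 2 follows by naturality.

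For part 3 let $\Phi$ represent $\phi(\tau_y(b))$. From $\tau_y(bub^{-1})=\tau_y(b)\tau_y(u)\tau_y(b)^{-1}$ we get $\J_I\circ\ad(b)=\Phi\J_I$. Since $\tau_y(b)$ commutes with $\tau_{y'}(B_I)$, we also have $\Phi\J_I=\J_I$.

For part 4, a restriction with cyclic image gives a germ $B_I\to\mathbb{Z}$. Its $\Aut(B_I)$-orbit is finite by part 2, so it is trivial by Lemma \ref{noZ}. Thus the twisting for $I'$ restricts to a twisting for $I$, and Lemma \ref{tree} applies. $\square$

\subsection{Propagating from small ranks}

\begin{lemma}\label{prop} If $I\subseteq I'$ with $|I|\ge6$ and $|I'|\le n-4$, then restriction is a bijection $\J_{I'}\to\J_I$.
\end{lemma}

\pf Put $J=I'\cup\{l\}$ with $l\notin I'$. Every member of $\J_{I'}$ extends to a member of $\J_J$. Fix $i\in J$, and write $x=x_i$ and $C=B_{J\setminus\{i\}}$. Choose $M$ so that all members of $\J_J$ are defined on a characteristic subgroup containing all $M$th powers. For $\theta\in\J_J$, and $u$ in a finite index subgroup of $C$, we have
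\begin{equation}\label{power}
\theta\big(\tau_x(u)(x^M)\big)=\theta\big((u^{-1}x)^M\big)=\theta_0(u)^{-1}\cdots\theta_{M-1}(u)^{-1}\,\theta(x^M).
\end{equation}
Here $\theta_t=\theta\circ\ad(x^t)|_C$, which is trivial or nonabelian by Lemma \ref{JI}.

Suppose first that $\theta(x^M)=1$. For $u$ in a finite index subgroup of $C$, the element $\tau_x(u)\in\Aut(B_J)$ preserves the $F$-orbit of $\theta$. That is, $\theta\tau_x(u)=\Phi\theta$ for some $\Phi \in \Aut(F)$. So the left side of (\ref{power}) is trivial. All exponents on the right have the same sign, so Lemma \ref{free} shows that every $\theta_t$ is trivial. In particular $\theta$ is trivial on $C$. If $i\ne l$ we repeat this with $l$ in place of $i$. In any case $\theta$ is trivial on $B_{I'}$.

Thus an extension to $\J_J$ of a member of $\J_{I'}$ is nontrivial on the powers of every $x_i$ with $i\in J$. Hence restriction maps $\J_{I'}$ onto $\J_I$.

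Now suppose that two such extensions $\theta,\theta'$ agree on $B_I$, and take $i\in I$. Consider all pairs in $\J_J\times\J_J$ with the same nonabelian restriction to $B_{I\setminus\{i\}}$. This set contains $(\theta,\theta')$. It is a finite union of $F$-orbits, because the $F$-orbits of the two members determine that of the pair. It is invariant under the $\tau_x(u)$ with $u\in C$, as these fix $B_{I\setminus\{i\}}$.

So for $u$ in a finite index subgroup of $C$, a single $\Phi$ satisfies both $\theta\tau_x(u)=\Phi\theta$ and $\theta'\tau_x(u)=\Phi\theta'$. Since $\theta(x^M)=\theta'(x^M)$, the words (\ref{power}) for $\theta$ and $\theta'$ are equal. Their first letters are nontrivial and no cancellation occurs, so $\theta_0=\theta_0'$. That is, $\theta$ and $\theta'$ agree on $C$. Repeating the argument with $J\setminus\{i\}$ in place of $I$, and $l$ in place of $i$, shows that they agree on $B_{I'}$. $\square$

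\medskip

Write $\theta\cdot b$ for $\theta\circ\ad(b)$. This right action commutes with the left action of $F$.

\begin{proposition}\label{glue} There is an $\mathcal{E}$-invariant set $\J\subseteq\G(F_n)$ such that restriction is a bijection $\J\to\J_I$ whenever $6\le|I|\le9$. Each $\theta\in\J$ is represented by the homomorphism on
$$K_\theta=\{b\in F_n:\theta\cdot b\in F\theta\}$$
defined by $\theta\cdot b=\theta(b)\theta$.
\end{proposition}

\pf Put $I_0=\{1,\dots,6\}$ and $X=\J_{I_0}$. By Lemma \ref{prop} we may identify $X$ with $\J_I$ for every $I\supseteq I_0$ of size at most $9$. If $i \in I$, then precomposition with $\ad(x_i)$ is a permutation of $X$ which does not depend on $I$. As $F_n$ is free, these permutations define a right action of $F_n$ on $X$. It commutes with the free left action of $F$, which has finitely many orbits.

For $j\in X$, the equation $j\cdot b=\theta_j(b)j$ therefore defines a homomorphism $\theta_j$ on a finite index subgroup of $F_n$. If $b\in B_I$ lies in the domain of $j\in\J_I$, then $j\circ\ad(b)=j(b)j$. So $\theta_j$ restricts to $j$. Put $\J=\{\theta_j : j \in X\}$. The bijection $j\mapsto\theta_j$ respects both actions.

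The group $\Aut(F_n)$ is generated by elements $\alpha\in\Aut(B_{I_1})$ with $|I_1|=2$. For such an $\alpha$, a pair $(\alpha,\Phi)\in\mathcal{E}$ acts compatibly on the sets $\J_I$ with $I\supseteq I_0\cup I_1$. This gives a permutation $\beta$ of $X$ with $\beta(gj)=\Phi(g)\beta(j)$. Taking $I=I_0\cup I_1\cup\{i\}$ shows that $\beta(j\cdot x_i)=\beta(j)\cdot\alpha(x_i)$ for every $i$. Hence $\theta_{\beta(j)}=\Phi\theta_j\alpha^{-1}$, and $\J$ is $\mathcal{E}$-invariant.

Restriction is bijective for $I\supseteq I_0$ by construction. It is then bijective for the other $I$ by permuting the basis. $\square$

\subsection{The structure of embeddings}

\begin{theorem}\label{cover} Let $n\ge13$, and let $\phi:\Out(F_n)\to\Out(F)$ send Nielsen automorphisms to elements of infinite order. Then $\phi$ is a covering homomorphism, for a suitable isomorphism of $F$ with a finite index subgroup of $F_n$.
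\end{theorem}

\pf The hypothesis and Lemma \ref{tree} show that $\J\ne\emptyset$. We will show that $F_n$ acts simply transitively on $\J$. Choose $M$ so that all $M$th powers lie in all the subgroups $K_\theta$.

\step{Step 1: Words.} Fix $\theta\in\J$. For $\alpha$ in a finite index subgroup of $\Aut(F_n)$, there is a unique $s(\alpha)$ with $(\alpha,s(\alpha))\in\mathcal{E}$ and $s(\alpha)\theta=\theta\alpha$. The map $s$ is a homomorphism, and $s(\ad b)=\ad\theta(b)$ for $b \in K_\theta$.

Let $6\le|I|\le9$ and $y\in Y_I$. The lift $s\tau_y$ fixes the nonabelian image of $\theta|_{B_I}$. So for $g\in F$, formula (\ref{word}) expresses
$$u\mapsto g\cdot s(\tau_y(u))(g)^{-1}$$
as a reduced word $W_y(g)$ in the elements of $\J_I=\J$. This word is unchanged on passing to a subset or superset of $I$, so it does not depend on $I$. Let $c_y(g)\in\mathbb{Z}[\J]$ be its abelianization.

Now apply (\ref{word}) to the lift $s|_{P_I}$. Restricting to each factor and to a diagonal, we see that for $Y\subseteq Y_I$ the map $u\mapsto g\cdot s(\tau_Y(u))(g)^{-1}$ is a word in $\J$ with abelianization $\sum_{y\in Y}c_y(g)$.

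If $g=\theta(b)$ then $W_y(g)$ represents $u\mapsto\theta(b\cdot\tau_y(u)(b)^{-1})$, which we can expand. Each factorization $b=qyq'$ of the reduced word $b$ contributes the letter $\theta\cdot q$. Each factorization $b=qy^{-1}q'$ contributes the inverse of the letter $\theta\cdot qy^{-1}$. We call this the \emph{expansion} of $b$.

\step{Step 2: The action of $F_n$ is free.} Otherwise, let $b\ne1$ be a shortest element fixing some $\theta\in\J$. Then $b$ is cyclically reduced, and the points $\theta\cdot q$ are distinct as $q$ runs over the proper prefixes of $b$. Let $y$ be the first letter of $b$. The expansion of $b$ is then a nonempty word with distinct letters. But $\theta(b)=1$, so $W_y(\theta(b))$ is empty. This is a contradiction, and so each $\theta:K_\theta\to F$ is injective.

\step{Step 3: Axes.} Let $w=x_l$, and consider the tree $T(\phi\tau_w)$ for some $I$ of size $6$ not containing $l$. For $t>0$ the expansion of $w^{Mt}$ is a positive word in the letters $\theta\cdot w^i$. So $\theta(w^M)$ is hyperbolic, and the labels on its axis are the $\theta\cdot w^i$ with $i\in\mathbb{Z}$. This holds for every $\theta\in\J$. Commuting hyperbolic elements share an axis. Hence if $\theta'(w^M)$ and $\theta''(w^M)$ commute, then $\theta''\in\theta'\cdot\langle w\rangle$, and these two elements of $F$ are equal.

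It follows that if a word in $\J$ vanishes at $u=w^{Mt}$ for arbitrarily large $t$, then its exponent sum over each $\langle w\rangle$-orbit is zero. To see this, repeatedly merge adjacent letters from the same $\langle w\rangle$-orbit and delete those with exponent zero. By Baumslag's lemma nothing can remain.

\step{Step 4: The action of $F$ preserves $F_n$-orbits.} Fix $g\in F$ and let $\mathcal{O}=\theta\cdot F_n$. For each $i$ let $e_i\in\mathbb{Z}$ be the sum over $\mathcal{O}$ of the coefficients of $c_{x_i}(g)+c_{x_i^{-1}}(g)$.

Fix $l$, and put $w=x_l$ and $z=\theta(w^M)$. Choose $I,I'$ of size $6$ with $I\cap I'=\{l\}$. Let $Y_1=Y_I$ and $Y_2=\{x_i^{\pm1}:i\in I\setminus\{l\}\}\subseteq Y_{I'}$. Then
$$\tau_{Y_1}(w^{Mt})\,\tau_{Y_2}(w^{Mt})=\ad(w^{-Mt}).$$
For sufficiently divisible $t$ put $D_i(t)=g\cdot s(\tau_{Y_i}(w^{Mt}))(g)^{-1}$. Applying $s$ to the relation above and evaluating at $g$ gives
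$$D_1(t)\;z^{-t}\;D_2(-t)^{-1}\;(gzg^{-1})^t=1.$$
By Step 1 the left side is a word in $\J$ evaluated at $w^{Mt}$, and this word has abelianization
$$\sum_{y\in Y_1\cup Y_2}c_y(g)-[\theta]+[g\theta].$$
By Step 3 its coefficients sum to zero over $\mathcal{O}$. Thus $\sum_{i\ne l}e_i=\epsilon$, where $\epsilon=0$ if $g\theta\in\mathcal{O}$ and $\epsilon=1$ otherwise.

This holds for every $l$. So the $e_i$ are all equal, and $(n-1)e_1=\epsilon$. Since $e_1$ is an integer we get $\epsilon=0$. Hence $g\theta\in\mathcal{O}$ for all $g$, which says that $\theta:K_\theta\to F$ is onto.

\step{Step 5: There is only one orbit.} Let $\theta'\in\J$. By Step 4 we can write $\theta'(w^M)=\theta(b)$. The axis of $\theta(b)$ in $T(\phi\tau_w)$ is covered by translates of the path spelling $W_w(\theta(b))$. By the expansion of $b$ and Step 4, all labels on these paths lie in $\mathcal{O}$. By Step 3 the label $\theta'$ occurs on the axis. So $\J=\mathcal{O}$.

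Finally let $\Omega=F\backslash\J$. The group $\mathcal{E}/F=\Aut(F_n)$ acts on this finite set, and $F_n$ acts transitively. The stabilizer $E$ of $F\theta$ meets $F_n$ in $K_\theta$. For $\alpha\in E$ some representative $\Phi$ of $\phi([\alpha])$ satisfies $\Phi\theta=\theta\alpha$. So the isomorphism $\theta:K_\theta\to F$ identifies $\phi$ with the covering homomorphism of $\Omega$. $\square$

\medskip

We can now combine the two halves of the paper.

\begin{theorem}\label{main} Let $p$ be the smallest prime not dividing $n-1$.
\begin{enumerate}
\item If $n$ is sufficiently large, or if $n \ge 72$ is even, the smallest $m>n$ such that $\Out(F_n)$ embeds in $\Out(F_m)$ is $p^n(n-1)+1$.
\item If $n$ is sufficiently large and $n<m\le (\log n)^{3n/2}$, there is an embedding if and only if $m=\ell^n(n-1)+1$ with $\ell>1$ coprime to $n-1$. Every such embedding comes from a splitting of (\ref{seq}) with $K=[F_n,F_n]F_n^\ell$.
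\end{enumerate}
\end{theorem}

\pf The embeddings exist by Theorem \ref{BV}. Conversely, by Theorem \ref{cover} any embedding is a covering homomorphism, of depth $(m-1)/(n-1)>1$. Part 2 now follows from Theorem \ref{abelian}.

The product of the primes below $p$ divides $n-1$, so $p=O(\log n)$ by Chebyshev's bound. Hence $p^n(n-1)+1$ lies in the range of part 2 when $n$ is large. Since $p$ is the smallest $\ell>1$ coprime to $n-1$, this proves part 1 for large $n$. For even $n\ge72$ we have $p=2$, and Theorem \ref{abelian} rules out depths strictly between $1$ and $2^n$. $\square$

\section{Applications and extensions}\label{apps}

\subsection{Large values of $m$}

The rank of a covering homomorphism is determined by its depth. So Theorem \ref{cover} gives a negative answer to the last part of the question of Bridson and Vogtmann.

\begin{corollary}\label{cong} If $n\ge13$ and $\Out(F_n)$ embeds in $\Out(F_m)$, then $m\equiv1 \pmod{n-1}$.
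\end{corollary}

\subsection{Characteristic alternating quotients}

The ``baby Wiegold conjecture'' predicts that for $n\ge3$ no finite simple group is a quotient of $F_n$ by a characteristic subgroup. Hanany \cite{Han} has results in this direction for groups of Lie type. Theorem \ref{abelian} covers a range of alternating groups.

\begin{corollary} If $n$ is sufficiently large and $7\le k\le(\log n)^{3n/2}$, then $A_k$ is not a quotient of $F_n$ by a characteristic subgroup.
\end{corollary}

\pf Otherwise $\Aut(F_n)$ would act on $k$ points through $\Aut(A_k)=S_k$. The subgroup $F_n$ would act as $A_k$, which is transitive and nonabelian. $\square$

\section{Questions and future directions}\label{future}

\subsubsection*{The first nonabelian cover}

The bound $(\log n)^{3n/2}$ comes from the $(2D)!$ terms of the standard identity, and we see no reason for it to be sharp. What is the smallest depth of a covering homomorphism for which $F_n$ acts on $\Omega$ through a nonabelian group? Is it doubly exponential in $n$?

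\subsubsection*{Small ranks}

For $n\ge13$, Theorem \ref{cover} turns the embedding problem into a question about finite index subgroups of $\Aut(F_n)$. Is $p^n(n-1)+1$ the smallest rank for all of these $n$?

\subsubsection*{Torsion images of Nielsen automorphisms}

Our results say nothing about homomorphisms $\Out(F_n)\to\Out(F_m)$ which kill a power of a Nielsen automorphism. For $SL_n(\mathbb{Z})$ with $n \ge 3$, killing a power of an elementary matrix leaves a finite group. If these homomorphisms likewise always have finite image, then Theorem \ref{main} also identifies the smallest $m>n$ admitting a homomorphism with infinite image.

\end{document}
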